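# All-pairs minimum cuts under any number of edge updates, in near-quadratic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We preprocess an $n$-vertex undirected multigraph into $n^2\cdot\mathrm{poly}(f,\log n)$ space. Given any two vertices and any $f$ edge insertions and deletions, the structure reports the exact new minimum cut value in $\mathrm{poly}(f,\log n)$ time. The bounds do not depend on the connectivity of the graph. An all-pairs oracle with such guarantees was previously known only for $f=1$, and quadratic space is necessary already for $f=2$ and one fixed pair. We obtain the same bounds for Steiner minimum cuts, which answers a question of Bhanja. The main tool is a covering theorem for the near-minimum cuts of all pairs, derived from an extension of the 3-Star Lemma to odd cycles.

## 1. Introduction

Let $G=(V,E)$ be an undirected multigraph with $n$ vertices and $m$ edges. An *$f$-update* of $G$ is a graph $G'$ obtained by at most $f$ edge insertions and deletions in total. A *sensitivity oracle* preprocesses $G$ and answers questions about $G'$, given the list of changes. Space is measured in words of $\Theta(\log(n+m))$ bits, and $\tilde O$ hides powers of $\log n$.

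### Previous results

| Problem | Updates | Space | Query time | Source |
|---|---|---|---|---|
| all pairs | 1 | $O(n^2)$ | $O(1)$ | [BP22] |
| all pairs | 1 failure | $O(n)$ | $O(n)$ | [BPP26] |
| one fixed pair | 2 | $O(n^2)$ | $O(1)$ | [BBP23] |
| Steiner set of size $\sigma$ | 2 | $O((n-\sigma)^2+n)$ | $O(1)$ | [Bha24] |
| one fixed pair | $f$ | $\tilde O(f^2n^2)$ | $\tilde O(f^{3\omega})$ | [CKS26] |
| global cut | $f$ | $\tilde O(f^2n^3)$ or $O(fm^2)$ | $\mathrm{poly}(f,\log n)$ | [CKS26] |
| all pairs, values up to $k$ | $f$ | $\tilde O(k^2n^2)$ | $\tilde O((fk^2)^\omega)$ | [CKS26] |
| **all pairs, or a Steiner set** | $f$ | $\tilde O(f^4n^2)$ | $\tilde O(f^9)$ | **this paper** |

Here $\omega$ is the matrix multiplication exponent. The results of Choudhary, Kumar and Saggi [CKS26] also hold in directed graphs. Storing their fixed-pair oracle for every pair solves the exact all-pairs problem in $\tilde O(f^2n^4)$ space.

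Bhanja [Bha24] asked for a Steiner oracle for $f>2$. He also proved that two updates require $\Omega((n-\sigma)^2)$ bits. In particular, they require $\Omega(n^2)$ bits for a single fixed pair.

### New results

**Theorem 1 (all pairs).** For every undirected multigraph $G$ and every $f\ge1$, a randomized polynomial-time algorithm builds a structure of size $\tilde O(f^4n^2)$. With probability at least $1-1/n$, the following holds simultaneously for all $s\ne t$ and all $f$-updates $G'$. The structure returns the minimum $(s,t)$-cut value of $G'$ in time $\tilde O(f^9)$, and a minimum $(s,t)$-cut in time $\tilde O(f^9n)$.

**Theorem 2 (Steiner cuts).** For any set $S_0\subseteq V$ with $|S_0|\geq2$, fixed at preprocessing, the same guarantees hold for the minimum cut of $G'$ that splits $S_0$.

For $2\le f\le\mathrm{polylog}\,n$, Theorem 1 is optimal in both space and query time up to polylogarithmic factors. So all pairs together cost essentially no more than one pair. Theorem 2 is optimal in the same sense when $n-|S_0|=\Omega(n)$. It does not recover the smaller space of [Bha24] when $S_0$ contains almost all vertices. We have not optimized the exponents of $f$ and $\log n$.

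### Approach

A minimum $(s,t)$-cut of $G'$ is within $f$ of minimum in $G$. We show that all such near-minimum cuts, over all pairs, can be handled by a few simple laminar families on subsets of $V$, which we call *spiders*. We then show that all the cut problems defined by one spider can share one algebraic table of near-quadratic size.

## 2. Definitions and the two main tools

Put $\ell=\lceil\log_2n\rceil+1$, and write $X+v$ for $X\cup\{v\}$. Let $c(X,Y)$ be the number of edges between disjoint sets $X$ and $Y$, and let $c(X)=c(X,\overline X)$. We use submodularity and posimodularity:
$$c(X)+c(Y)\ge c(X\cap Y)+c(X\cup Y),\qquad c(X)+c(Y)\ge c(X\setminus Y)+c(Y\setminus X).$$
Let $\lambda(s,t)$ be the minimum $(s,t)$-cut value, with $\lambda(s,s)=\infty$. We write $c',\lambda'$ and so on for the same quantities in the updated graph.

A set $X$ *meets* $S$ if $X\cap S\neq\emptyset$, and *misses* $S$ otherwise. It *splits* $S$ if both $X$ and $\overline X$ meet $S$. Its *trace* on $S$ is $X\cap S$. For $T\subseteq S$, define
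$$\mu_S(T)=\min\{c(X):X\cap S=T\},\qquad \mathrm{ex}_S(X)=c(X)-\mu_S(X\cap S).$$
The *excess* $\mathrm{ex}_S(X)$ is nonnegative, is unchanged by complementing $X$, and does not increase when $S$ grows.

By submodularity, there is a unique inclusion-minimal set $M(T)$ attaining $\mu_S(T)$. For fixed $S$,
$$T_1\subseteq T_2\ \Rightarrow\ M(T_1)\subseteq M(T_2),\qquad T_1\cap T_2=\emptyset\ \Rightarrow\ M(T_1)\cap M(T_2)=\emptyset.\tag{1}$$
Indeed, in the first case submodularity shows that $M(T_1)\cap M(T_2)$ attains $\mu_S(T_1)$. In the second, posimodularity shows that $M(T_1)\setminus M(T_2)$ does.

A *$\theta$-class* is an equivalence class of the relation $\lambda(u,v)\ge\theta$. A *class* is a $\theta$-class for some integer $\theta$. Classes form a laminar family. The $\theta$-classes are the components of a Gomory–Hu tree [GH61] after deleting its edges of weight less than $\theta$.

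**Definition.** A *spider* consists of a terminal set $S$ and pairwise disjoint sequences of terminals, called *legs*. Some terminals may lie on no leg. A *prefix* is the vertex set of a nonempty initial segment of a leg. The spider *captures* $X$ if $X\cap S$ is a prefix.

**Theorem 3 (covering).** Let $k\ge1$, let $K=4k(2\ell+1)+1$, and let $U$ be a $K$-class. In polynomial time one can assign to each unordered pair of distinct $s,t\in U$ a *center* $r=r(s,t)\in U$ with
$$\lambda(s,r)\ge\lambda(s,t),\qquad\lambda(t,r)\ge\lambda(s,t).$$
One can also sample in polynomial time a spider, with terminals in $U$, that has the following property. Let $r=r(s,t)$, and let $X\subseteq V$ satisfy $t\in X$, $r\notin X$ and $c(X)\le\lambda(t,r)+k$. Then, with probability $\Omega(1/(k\ell^{10}))$, both $t$ and $r$ are terminals and the spider captures $X$ or $\overline X$.

**Theorem 4 (spider oracle).** Let $H$ be the disjoint union of a multigraph $H_1$ on $n_1\le n$ vertices and a multigraph $H_0$ on at most $n$ vertices. Fix a spider with terminal set $S\subseteq V(H_1)$, and let $q\le n^{O(1)}$. In polynomial time one can build a structure of size $\tilde O(q^2n_1^2)$, together with a *shared table* of size $O(q^2n^2)$ that depends neither on $H_1$ nor on the spider. They support the following queries.

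- **(a)** Given a $q$-update of $H$, a leg with prefixes $T_1\subset\dots\subset T_p$, and indices $i\le j$, return $\min_{i\le a\le j}\mu'_S(T_a)$. The time is $\tilde O(q^7)$, and $\tilde O(q^6)$ if $i=j$.
- **(b)** Given a $q$-update of $H_0$ and vertices $s,t$ of $H_0$, return $\min(2q,\lambda'(s,t))$ in time $\tilde O(q^6)$, using only the shared table.

Each query fails with probability at most $n^{-C}$, for any prescribed constant $C$.

Sections 3 and 4 prove Theorem 3. Section 5 proves Theorem 4. Section 6 deduces Theorems 1 and 2.

## 3. An odd-cycle inequality

For $L=3$, the next lemma is the classical three-set inequality behind the 3-Star Lemma of Dinitz and Vainshtein [DV00] and its generalization in [Bha24]. Proving cut inequalities by a map that does not increase Hamming distance is a known method; see, for example, [BNO+15].

**Lemma 5.** Let $L\ge3$ be odd and let $X_1,\dots,X_L\subseteq V$, with indices modulo $L$. There are sets $Y_1,\dots,Y_L$ such that $Y_i$ agrees with $X_i$ outside $X_{i-1}\cup X_{i+1}$, and
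$$c\Big(\bigcap_iX_i\Big)+\sum_ic(Y_i)\le\sum_ic(X_i).$$

*Proof.* For a cyclic word $x\in\{0,1\}^L$, define bits $\psi_*(x),\psi_1(x),\dots,\psi_L(x)$ as follows.

- $\psi_*(x)=1$ exactly when $x$ is the all-ones word.
- $\psi_i(x)=1$ exactly when $x$ is not all ones and a maximal run of ones of odd length starts at position $i$.

We claim that changing one bit $x_j$ from 0 to 1 changes exactly one bit of $\psi(x)$.

If the new word is all ones, the old word had a single run, of even length $L-1$. So only $\psi_*$ changes.

Otherwise, let $a,b\ge0$ be the lengths of the runs immediately before and after $j$. They merge into a run of length $a+b+1$ starting at $j-a$. Only the two distinct bits $\psi_{j-a}$ and $\psi_{j+1}$ can change. The first goes from $a\bmod2$ to $(a+b+1)\bmod2$, so it changes exactly when $b$ is even. The second goes from $b\bmod2$ to $0$, so it changes exactly when $b$ is odd. This proves the claim.

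Hence $\psi$ does not increase Hamming distance. Let $x(v)$ record which sets $X_i$ contain $v$, and put $Y_i=\{v:\psi_i(x(v))=1\}$. Summing the distance inequality over all edges gives the stated inequality. Finally, $x_{i-1}=x_{i+1}=0$ implies $\psi_i(x)=x_i$. ∎

Fix $k,K,U$ as in Theorem 3 until the end of Section 4.

**Corollary 6.** Let $z,\rho\in U$, and let $L$ be odd with $3\le L\le2\ell+1$. There is no cyclic sequence of $L$ pairs of sets $(X_i,S_i)$ such that, for every $i$,
$$z\in X_i,\qquad\rho\notin X_i,\qquad \mathrm{ex}_{S_i+\rho}(X_i)\le4k,\qquad X_i\text{ misses }S_{i-1}\cup S_{i+1}.$$

*Proof.* In such a sequence, $S_i+\rho$ lies outside $X_{i-1}\cup X_{i+1}$. So the set $Y_i$ of Lemma 5 has the same trace on $S_i+\rho$ as $X_i$, and $c(Y_i)\ge c(X_i)-4k$. Therefore $c(\bigcap_iX_i)\le4kL<K$. But this intersection separates $z$ from $\rho$, and $\lambda(z,\rho)\ge K$. ∎

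**Corollary 7.** Let $z,\rho\in U$. Consider at most $n$ indices $\alpha$, each with a set $S_\alpha$ and a family $\mathcal G_\alpha$ of sets containing $z$ but not $\rho$. Suppose that
$$\mathrm{ex}_{S_\alpha+\rho}(X\cap Y)\le4k\qquad\text{for all }X,Y\in\mathcal G_\alpha .$$
Say that $\alpha\ne\beta$ *conflict* if some member of $\mathcal G_\alpha$ misses $S_\beta$ and some member of $\mathcal G_\beta$ misses $S_\alpha$. Then the conflict graph has a proper coloring with $2\ell$ colors, computable in polynomial time from that graph.

*Proof.* The graph has no odd cycle of length at most $2\ell+1$. Otherwise, at each vertex of the cycle, intersect the two sets that witness its two conflicts. The resulting sequence contradicts Corollary 6.

Now use standard ball growing. Let $B_d$ be the ball of radius $d$ around some vertex, and take the least $d$ with $|B_{d+1}|\le2|B_d|$. Then $d\le\log_2n$. An edge within one distance layer of $B_d$ would give an odd cycle of length at most $2d+1$, so $B_d$ is bipartite. Color $B_d$ with two colors, remove $B_{d+1}$, and continue in the remaining graph with the same two colors.

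This properly colors at least half of the vertices. Repeating $\ell$ times with fresh colors finishes the coloring. ∎

## 4. Proof of the covering theorem

We use the same construction twice: first within a class, and then across classes.

### 4.1 Two types of system

A *system* has a root $\rho\in U$ and at most $n$ *items*. Item $\alpha$ has a terminal set $S_\alpha\subseteq U$ and an *anchor* $z_\alpha\in S_\alpha$. It also has *admissible sets*, an excess function $\varepsilon_\alpha$, and *targets*. These are defined in one of two ways.

**Type I.** Each $S_\alpha=\{z_\alpha\}$, and the anchors are distinct and different from $\rho$.

- $X$ is admissible for $\alpha$ if $z_\alpha\in X$ and $\rho\notin X$.
- $\varepsilon_\alpha(X)=c(X)-\lambda(z_\alpha,\rho)$.
- A target is an admissible set with $\varepsilon_\alpha(X)\le k$.

**Type II.** The sets $S_\alpha$ may overlap. Item $\alpha$ has a chain $\mathcal T_\alpha$ of proper subsets of $S_\alpha$, all containing $z_\alpha$.

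- $X$ is admissible for $\alpha$ if $\rho\notin X$, $X$ splits no $S_\beta$ with $\beta\ne\alpha$, and either $S_\alpha\cap X$ or $S_\alpha\setminus X$ belongs to $\mathcal T_\alpha$.
- $\varepsilon_\alpha(X)=\mathrm{ex}_{S_\alpha}(X)$.
- A target is an admissible set with $S_\alpha\cap X\in\mathcal T_\alpha$ and $\varepsilon_\alpha(X)\le k$.

We say that $X$ meets item $\beta$ if it meets $S_\beta$. In both types, an admissible set for $\alpha$ meets $\alpha$ and satisfies $\varepsilon_\alpha(X)\ge\mathrm{ex}_{S_\alpha+\rho}(X)\ge0$. A target contains the anchor of every item it meets.

An item has $O(n)$ possible traces. For each trace, admissibility only forces certain vertices in, forces others out, and keeps certain vertices together. Hence any efficiently computable submodular function can be minimized over these sets in polynomial time, even with further vertices forced in or out. Every test in the constructions below has this form.

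**Lemma 8 (exchange).** Let $\alpha\ne\beta$. Suppose $X$ is admissible for $\alpha$ and meets $\beta$, and $Y$ is admissible for $\beta$. Put $e=\varepsilon_\alpha(X)+\varepsilon_\beta(Y)$.

1. Some set $X^*$ admissible for $\alpha$ satisfies $Y\setminus X\subseteq X^*\subseteq X\cup Y$ and $\varepsilon_\alpha(X^*)\le e$.
2. If the system has type I, or if $Y$ misses $S_\alpha$, then $X\cap Y$ is admissible for $\beta$ and $\varepsilon_\beta(X\cap Y)\le e$.

*Proof.* We have $S_\beta\subseteq X$. In type I, $X\cup Y$ is admissible for $\alpha$ and $X\cap Y$ is admissible for $\beta$. The same holds in type II when $Y$ misses $S_\alpha$: the union has the trace of $X$ on $S_\alpha$, and the intersection has the trace of $Y$ on $S_\beta$. In both cases submodularity gives
$$\varepsilon_\alpha(X\cup Y)+\varepsilon_\beta(X\cap Y)\le e,$$
and we take $X^*=X\cup Y$.

In the remaining case the type is II and $S_\alpha\subseteq Y$. Then $Y\setminus X$ is admissible for $\alpha$, with trace $S_\alpha\setminus X$. Likewise $X\setminus Y$ is admissible for $\beta$, with trace $S_\beta\setminus Y$. Complementary traces have equal minimum cut values, so posimodularity gives
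$$\varepsilon_\alpha(Y\setminus X)+\varepsilon_\beta(X\setminus Y)\le e.$$
Take $X^*=Y\setminus X$. ∎

### 4.2 The targets containing one vertex form few chains

**Lemma 9.** Fix a system and $z\in U$. The items that have a target containing $z$ can be colored with $4\ell^2$ colors so that the following holds for each color class $\mathcal C$. The set $S_{\mathcal C}=\bigcup_{\alpha\in\mathcal C}S_\alpha$ has a linear order in which $X\cap S_{\mathcal C}$ is an initial segment whenever $X$ is a target of an item of $\mathcal C$ and $z\in X$. The coloring and orders are computable in polynomial time.

*Proof.* It suffices to make these traces nested. The order is then found by testing, for each pair $u,v$, whether one of these targets contains $u$ but not $v$.

*Type I.* Let $\mathcal G_\alpha$ consist of the admissible sets that contain $z$ and have excess at most $2k$. By submodularity, the intersection of two members has excess at most $4k$. Use the coloring of Corollary 7.

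Suppose two targets $X,Y$ containing $z$ have incomparable traces on $S_{\mathcal C}$. Choose $\alpha,\beta\in\mathcal C$ with $z_\alpha\in X\setminus Y$ and $z_\beta\in Y\setminus X$. If $X$ is a target of $\alpha$, then $X\in\mathcal G_\alpha$. Otherwise, intersect $X$ with a target of $\alpha$ containing $z$; by Lemma 8(2), the result lies in $\mathcal G_\alpha$. Either way, a member of $\mathcal G_\alpha$ misses $S_\beta$. Symmetrically, a member of $\mathcal G_\beta$ misses $S_\alpha$. So $\alpha$ and $\beta$ conflict, a contradiction.

*Type II.* Let $\mathcal G_\alpha$ consist of the targets of $\alpha$ that contain $z$. Two members have nested traces on $S_\alpha$. By submodularity, their intersection and their union both have excess at most $2k$.

We can therefore apply Corollary 7 twice: to the families $\mathcal G_\alpha$, and to the families of their complements with $z$ and $\rho$ exchanged. Take the product coloring.

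Let $\alpha\ne\beta$ have the same color, and let $X\in\mathcal G_\alpha$ and $Y\in\mathcal G_\beta$. At least one of
$$S_\beta\subseteq X,\qquad S_\alpha\subseteq Y$$
holds, by the first coloring. At most one holds, by the second. Varying $X$ with $Y$ fixed, and vice versa, shows that which one holds does not depend on $X$ and $Y$. Write $\alpha\prec\beta$ if $S_\alpha\subseteq Y$; in that case $X$ misses $S_\beta$. This defines a tournament on the color class.

Suppose $\alpha_1\prec\alpha_2\prec\alpha_3\prec\alpha_1$, and choose $X_i\in\mathcal G_{\alpha_i}$. By Lemma 8(2), $X_i\cap X_{i+1}$ is admissible for $\alpha_i$ with excess at most $2k$. It contains $z$ and misses the other two items. This contradicts Corollary 6 with $L=3$.

Hence $\prec$ is a linear order. A member of $\mathcal G_\alpha$ contains the terminal sets of all earlier items, misses those of all later items, and has its trace on $S_\alpha$ in the chain $\mathcal T_\alpha$. So the traces on $S_{\mathcal C}$ are nested. ∎

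### 4.3 A random spider for a system

**Proposition 10.** For any system, one can sample in polynomial time a spider whose terminal set $S$ satisfies $\rho\in S\subseteq\bigcup_\alpha S_\alpha+\rho$, with $\rho$ on no leg. For every item $\alpha$ and every target $X$ of $\alpha$,
$$\Pr[\,S_\alpha\subseteq S\text{ and the spider captures }X\,]=\Omega(\ell^{-5}).$$

*Proof.* **Neighborhoods.** Let $\mathcal A$ be a set of items, and let $\|X\|$ count the items of $\mathcal A$ that $X$ meets. This function is monotone, subadditive and submodular. For $\alpha\in\mathcal A$, a scale $N\in\{1,2,4,\dots,2^{\ell-1}\}$ and $d\in\{2,4\}$, define
$$Z_N^d(\alpha)=\Big\{\pi\in\mathcal A:\ \text{some }X\ni z_\pi\text{ admissible for }\alpha\text{ has }\ \frac{\varepsilon_\alpha(X)}k+\frac{\|X\|}N\le d\Big\}.$$
These sets are computable in polynomial time.

We claim that each $\pi$ belongs to $Z^4_N(\alpha)$ for at most $16N$ items $\alpha$. Choose a witness $X_\alpha$ for each such item. It has excess at most $4k$ and meets at most $4N$ items. Join $\alpha$ and $\beta$ if $X_\alpha$ meets $\beta$ or $X_\beta$ meets $\alpha$. This graph has average degree at most $8N-2$. By Corollary 6 with $z=z_\pi$, it has no independent set of size three. Turán's bound now gives the claim.

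Summing over $\pi$ and the $\ell$ scales gives
$$\sum_{\alpha\in\mathcal A}\sum_N\frac{|Z^4_N(\alpha)|}{N}\le16\ell|\mathcal A|.$$
Call $\alpha$ *typical in $\mathcal A$* if $|Z^4_N(\alpha)|\le32\ell N$ for every $N$. By Markov's inequality, at least half of the items are typical.

Let $\mathcal A_1$ contain all items. Obtain $\mathcal A_{j+1}$ from $\mathcal A_j$ by removing the items typical in $\mathcal A_j$. Every item is then typical in one of $\mathcal A_1,\dots,\mathcal A_\ell$.

**Sampling.** Choose $j$, a scale $N$ and one of the $4\ell^2$ colors, uniformly and independently. From now on, $\mathcal A=\mathcal A_j$.

1. Make each item of $\mathcal A$ a *pivot* independently with probability $1/(64\ell N)$.
2. An item $\beta\in\mathcal A$ *joins* a pivot $\pi$ if $\pi\in Z^2_N(\beta)$ and $\beta$ has the chosen color in the coloring of Lemma 9 for $z_\pi$. If several pivots qualify, it joins just one of them.
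3. Let $S$ consist of $\rho$ and the terminals of all items that joined a pivot.
4. The leg of $\pi$ consists of the vertices other than $\rho$ that belong to an item that joined $\pi$ and to no item that joined another pivot. Order it as in Lemma 9 for $z_\pi$ and the chosen color.

The legs are pairwise disjoint.

**Analysis.** Fix a target $X$ of $\alpha$. With probability at least $\ell^{-2}$, the item $\alpha$ is typical in $\mathcal A$ and $N/2<\|X\|\le N$. Condition on this. Every item of $\mathcal A$ met by $X$ has its anchor in $X$, and so belongs to $Z^2_N(\alpha)$.

Consider the event that $Z^4_N(\alpha)$ contains exactly one pivot $\pi$, and that $X$ meets $\pi$. Its probability is at least
$$\frac N2\cdot\frac1{64\ell N}\Big(1-\frac1{64\ell N}\Big)^{32\ell N}\ge\frac1{256\ell}.$$
In this event $z_\pi\in X$, so $\alpha$ is colored in the coloring for $z_\pi$. With probability $1/(4\ell^2)$ it has the chosen color. It then joins $\pi$, and $S_\alpha\subseteq S$.

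Suppose that $X$ meets another item $\beta$, which joined a pivot $\pi'$. We show that $\pi'=\pi$. Let $Y$ witness $\pi'\in Z^2_N(\beta)$.

- If $z_{\pi'}\in X$, then $X$ witnesses $\pi'\in Z^4_N(\alpha)$.
- Otherwise $z_{\pi'}\in Y\setminus X$, so the set $X^*$ of Lemma 8(1) contains $z_{\pi'}$. Since $\|X^*\|\le\|X\|+\|Y\|$, we have $\varepsilon_\alpha(X^*)/k+\|X^*\|/N\le4$. Again $\pi'\in Z^4_N(\alpha)$.

As $\pi$ is the only pivot in $Z^4_N(\alpha)$, we get $\pi'=\pi$.

Thus $X\cap S$ lies in the leg of $\pi$. It contains $z_\alpha$, and by Lemma 9 it is an initial segment of that leg. The total probability is $\Omega(\ell^{-2}\cdot\ell^{-1}\cdot\ell^{-2})$. ∎

### 4.4 Proof of Theorem 3

**Centers.** For $1\le j<\ell$, consider the classes $W\subseteq U$ with $2^j\le|W|<2^{j+1}$. Let $\mathcal W_j$ consist of the maximal ones. They are pairwise disjoint.

Inside one $W\in\mathcal W_j$, any two classes in this size range intersect. They therefore form a chain, and we choose a vertex $r_W$ common to all of them.

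For distinct $s,t\in U$, let $B$ be the $\lambda(s,t)$-class containing them. Its size determines $j$, and it lies in a unique $W\in\mathcal W_j$. Set $r(s,t)=r_W$. Since $r_W\in B$, the two required inequalities hold.

Fix such $s,t,j,W$ and $r=r_W$, and let $X$ be as in the theorem.

**Claim.** $X$ splits at most $k$ members of $\mathcal W_j$ other than $W$.

Root a Gomory–Hu tree at $r$. Each class is a connected subtree, so it has a top vertex. List the other split members as $W_1,\dots,W_a$, in nonincreasing order of the depth of their top vertices. Let $C_i$ be the set of descendants of the top vertex of $W_i$, including that vertex. Then $C_i$ contains $W_i$ and misses $W,W_{i+1},\dots,W_a$. If $W_i$ is a $\theta_i$-class, then $c(C_i)\le\theta_i-1$.

Put $X_i=X\cup C_1\cup\dots\cup C_i$. The set $X_{i-1}\cap C_i$ splits $W_i$, so its cut value is at least $\theta_i$. Submodularity gives $c(X_i)\le c(X_{i-1})-1$. The set $X_a$ still separates $t$ from $r$, so $a\le c(X)-\lambda(t,r)\le k$. This proves the claim.

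**Sampling.**

1. Choose $j$ uniformly. Keep each member of $\mathcal W_j$ independently with probability $1/(k+1)$.
2. For each kept class $W$, apply Proposition 10 to the type I system with root $r_W$ and anchors $W\setminus\{r_W\}$.
3. For every nonempty leg $D$ obtained from a kept class $W$, create a type II item $\alpha$ with $S_\alpha=D+r_W$. There are at most $n$ such items.
4. Toss one coin. On heads, each $\mathcal T_\alpha$ consists of the prefixes of its leg, and the anchor is the first vertex of the leg. On tails, it consists of their complements in $S_\alpha$, and the anchor is $r_W$.
5. Apply Proposition 10 to this type II system, with any fixed root $\rho\in U$. Output the resulting spider.

**Analysis.** By the claim, with probability $\Omega(1/(k\ell))$, step 1 chooses the right $j$, keeps $W$, and keeps no other class split by $X$.

The set $X$ is a target of the item $t$ in the type I system of $W$. So, with probability $\Omega(\ell^{-5})$, the vertex $t$ is a terminal of that system's spider and the trace of $X$ is a prefix of a leg $D$. In particular $t\in D$.

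Let $\alpha$ be the type II item of $D$. The set $X$ misses the other items made from $W$, and splits no item made from another class. Since $t,r\in S_\alpha$, we have $\mathrm{ex}_{S_\alpha}(X)\le c(X)-\lambda(t,r)\le k$.

If $\rho\notin X$, then $X$ is a target of $\alpha$ on heads. If $\rho\in X$, then $\overline X$ is a target of $\alpha$ on tails. Step 5 captures this target, and makes $t$ and $r$ terminals, with probability $\Omega(\ell^{-5})$. Multiplying the probabilities proves Theorem 3. ∎

## 5. Proof of the spider oracle theorem

Section 5.1 is a version of the algebraic approach to edge connectivity of [CLL13, AJ23], with low-rank updates as in [BS19]. Repairing one fixed flow by a small flow in its residual network is the idea behind the fixed-pair oracle of [CKS26]. The new steps are sharing the tables among legs and minimizing over a range of prefixes.

### 5.1 Small flows as ranks

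Put $\kappa=2q$. Consider a directed network with integer capacities $w(u,v)$. Write $w(X)$ for the capacity leaving $X$.

For each ordered pair $u\ne v$ and each $i\le\kappa$, take column vectors $a_{uvi}$ and $b_{uvi}$, each consisting of $\kappa$ new indeterminates over a prime field. Define matrices with $\kappa\times\kappa$ blocks, indexed by vertices:
$$A[u,v]=\sum_{i\le\min(w(u,v),\kappa)}a_{uvi}b_{uvi}^{\mathsf T},\qquad A[v,v]=0,\qquad P=(\mathrm{Id}-A)^{-1}.$$
Every principal submatrix of $\mathrm{Id}-A$ is invertible, since it becomes an identity matrix when all indeterminates are zero.

**Lemma 11.** Let $I,O$ be disjoint vertex sets, and let $F$ be the maximum flow value from $I$ to $O$. Then $\min(\kappa,F)\le\operatorname{rank}P[I,O]\le F$.

*Proof.* Let $X\supseteq I$ be a minimum cut. From $(\mathrm{Id}-A)P=\mathrm{Id}$ we get
$$(\mathrm{Id}-A)[X,X]\;P[X,\overline X]=A[X,\overline X]\;P[\overline X,\overline X].$$
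So $\operatorname{rank}P[I,O]\le\operatorname{rank}A[X,\overline X]\le w(X)=F$.

For the lower bound, take $d=\min(\kappa,F)$ simple paths from $I$ to $O$ that together respect the capacities. Assign to each use of an arc its own term in the definition of $A$. For uses by path $j$, set both vectors to the $j$th unit vector. Set all other vectors to zero.

Now $A$ is the adjacency matrix of $d$ vertex-disjoint directed paths on the row indices. It is nilpotent, so $P=\sum_{i\ge0}A^i$, and $P[I,O]$ contains a $d\times d$ identity submatrix. Substitution cannot increase rank. ∎

Suppose capacities change only between vertices of a set $Q$. With $\Delta=(A'-A)[Q,Q]$, the Woodbury identity gives
$$P'=P+P[\,\cdot\,,Q]\;\Gamma\;P[Q,\,\cdot\,],\qquad\Gamma=(\mathrm{Id}-\Delta P[Q,Q])^{-1}\Delta.\tag{2}$$
The inverse exists because $\mathrm{Id}-A$ and $\mathrm{Id}-A'$ are both invertible.

The shared table stores the vectors $a,b$ for $2n+2$ vertex labels, the multiplicities of $H_0$, and the matrix $P$ of $H_0$ with $w=c$. Lemma 11 and (2) then prove part (b). We continue to work symbolically, and substitute field elements in Section 5.5.

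### 5.2 A flow for each leg

Build a balanced binary tree whose leaves are the nonempty legs. For a node $\nu$, let $D_\nu$ be the union of the legs below it.

Fix a leg $D$ with prefixes $T_1\subset\dots\subset T_p$. Extend this chain by $T_{p+1}\subset\dots\subset T_d$, the sets $D_\nu$ of the proper ancestors of the leg. Put
$$M_i=M(T_i),\qquad\mu_i=c(M_i),\qquad M_0=\emptyset,\qquad M_{d+1}=V(H_1).$$
By (1), these sets are nested. Each is a minimum cut for its trace on $S$. Call the sets $M_{i+1}\setminus M_i$ *rings*.

We construct an integral flow $\varphi=\varphi_D$. This is an antisymmetric function with $|\varphi(u,v)|\le c(u,v)$ and zero net outflow at every nonterminal. Set $\varphi=0$ on $H_0$. Saturate every edge between different rings, directing it from the inner ring to the outer one.

Inside a ring $R=M_{i+1}\setminus M_i$, each nonterminal $v$ must then send out the net amount
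$$b(v)=c(v,M_i)-c(v,\overline{M_{i+1}}).$$
Terminals are unconstrained. By Gale's flow feasibility theorem [Gal57], a suitable integral flow inside $R$ exists if $|b(Y)|\le c(Y,R\setminus Y)$ for every $Y\subseteq R\setminus S$. This condition holds, because
$$c(Y,R\setminus Y)-b(Y)=c(M_i\cup Y)-c(M_i)\ge0,$$
$$c(Y,R\setminus Y)+b(Y)=c(M_{i+1}\setminus Y)-c(M_{i+1})\ge0.$$
Choose the flow inside $R$ by a deterministic rule that depends only on $(M_i,M_{i+1})$.

Let the residual network have capacities $w_D=c-\varphi_D$, and add two isolated vertices $\sigma,\tau$. Let $A_D$ and $P_D$ be its matrices. We have two properties.

- **(F1)** No residual arc leaves any $M_i$.
- **(F2)** If $X\cap S=T_i$, then $\varphi(X,\overline X)=\mu_i$. This holds because net outflow depends only on the trace, and the edges leaving $M_i$ are saturated.

### 5.3 Sharing the tables

The matrix $P_D$ is block diagonal with respect to $H_1,H_0,\sigma,\tau$. Its $H_0$ part is in the shared table, and its $\sigma$ and $\tau$ parts are identity matrices. It remains to store the $H_1$ parts.

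Let $\nu$ be a node, let $B=V(H_1)\setminus M(D_\nu)$, and let $D$ be any leg below $\nu$. By (F1), $A_D[M(D_\nu),B]=0$. Hence
$$P_D[M(D_\nu),B]=0,\qquad P_D[B,B]=(\mathrm{Id}-A_D[B,B])^{-1}.$$
The rings inside $B$ depend only on $\nu$. Therefore, **for $v\in B$, the block column $P_D[\,\cdot\,,v]$ and the values $\varphi_D(\cdot,v)$ are the same for all legs $D$ below $\nu$.**

We store these columns and flow values as follows:

- at the root $\nu$, for $v\notin M(D_\nu)$;
- at a node $\nu$ with parent $\nu^+$, for $v\in M(D_{\nu^+})\setminus M(D_\nu)$;
- at a leaf $D$, also for $v\in M(D)$.

By (1), the sets $M(D_\nu)$ on one level are disjoint, and so are those of the leaves. Thus $O(n_1\ell)$ block columns are stored, each of size $O(\kappa^2n_1)$. Each leg keeps $n_1$ pointers to its columns. Every entry of every $P_D$ is then available in constant time.

For $i\le p$, define
$$I_i=T_i+\sigma,\qquad O_i=(S\setminus T_i)+\tau.$$
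Take matrices of new indeterminates, $L_i$ with $\kappa$ rows and $R_i$ with $\kappa$ columns. For all $v\in V(H_1)\cup\{\sigma,\tau\}$, store the $\kappa\times\kappa$ matrices
$$L_iP_D[I_i,v],\qquad P_D[v,O_i]R_i.$$
For $v\in V(H_0)$ these products are zero. There are at most $n_1$ prefixes in total, so this takes $O(\kappa^2n_1^2)$ space.

Finally, store the multiplicities of $H_1$ and the values $\mu_i$. For each interval of prefixes in a leg, store an index minimizing $\mu_i$. The total space is $\tilde O(q^2n_1^2)$.

### 5.4 Answering a query

Fix the leg, and write $P=P_D$. Let $Q$ consist of $\sigma$, $\tau$ and the endpoints of the updated edges, so $|Q|\le2q+2$.

Obtain $\varphi'$ by clamping each $\varphi(u,v)$ to the interval $[-c'(u,v),c'(u,v)]$. Let $g(v)$ be the resulting change in the net outflow of $v$, with positive and negative parts $g^+(v),g^-(v)\ge0$. Put $\gamma=\sum_vg^-(v)$. Then $\gamma\le q$.

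Form the network with capacities $w'=c'-\varphi'$. Add arcs $\sigma\to v$ of capacity $g^-(v)$ and arcs $v\to\tau$ of capacity $g^+(v)$. This network differs from the stored one only inside $Q$. For $X\subseteq V(H)$ with trace $T_a$, (F2) gives
$$w'(X+\sigma)=c'(X)-\big(\mu_a+g(X)\big)+g^+(X)+g^-(\overline X)=c'(X)-\mu_a+\gamma .$$

For $i\le j$, let $h(i,j)$ be the maximum flow value from $I_i$ to $O_j$ in the new network. By the max-flow min-cut theorem,
$$\mu'_S(T_a)=\mu_a+h(a,a)-\gamma.\tag{3}$$
For $i\le a\le j$ we have $I_i\subseteq I_a$ and $O_j\subseteq O_a$. Also $\mu'_S(T_a)\le\mu_a+q$. Hence
$$h(i,j)\le h(a,a)\le\kappa.\tag{4}$$

By (F1) and Lemma 11, $P[I_i,O_j]=0$ whenever $i\le j$. Lemma 11 and (2) therefore give
$$h(i,j)=\operatorname{rank}\big(P[I_i,Q]\;\Gamma\;P[Q,O_j]\big).\tag{5}$$
This rank is at most $\kappa$, so multiplying by the generic matrices $L_i$ and $R_j$ preserves it. We compute $\Gamma$ once, in time $\tilde O(q^6)$. Each $h(i,j)$ then takes time $\tilde O(q^5)$, using the stored products.

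To minimize over an interval $[i,j]$, let $a$ be the stored index minimizing $\mu_a$ on it.

- If $h(a,a)=h(i,j)$, then $a$ also minimizes $\mu'_S(T_a)$, by (3) and (4). Return that value.
- Otherwise, split the interval in half, recurse on both halves, and return the smaller result.

We now bound the size of this recursion. The rank in (5) depends only on $\Gamma$, the row space of $P[I_i,Q]$ and the column space of $P[Q,O_j]$. As the index increases, the row spaces grow and the column spaces shrink. Their dimensions are at most $\kappa|Q|$. So there are at most $2\kappa|Q|$ steps $a\to a+1$ at which either space changes.

If an interval contains no such step, then $h(a,a)=h(i,j)$ throughout it, and it is not split. Thus $O(q^2)$ intervals are split at each depth. The total time is $\tilde O(q^7)$.

### 5.5 Substituting random values

Replace the indeterminates by independent uniform elements of a prime field of sufficiently large polynomial size.

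For a fixed query, the symbolic preprocessing and query use polynomially many inverses and ranks. All of them are preserved provided that the determinants of the inverted matrices, and the numerator of one maximal nonzero minor for each rank, do not vanish. These are nonzero polynomials of degree $n^{O(1)}$. By the Schwartz–Zippel lemma and a union bound, the computation agrees with the symbolic one with probability at least $1-n^{-C}$. A query that exceeds its time bound is aborted. This proves Theorem 4. ∎

## 6. Proofs of the main theorems

If $f>n$, storing $G$ and recomputing from scratch meets all the bounds. So assume $f\le n$.

### Proof of Theorem 1

Use Theorem 3 with $k=f$. Put $q=4K+2f=\tilde O(f)$. Store all values $\lambda(s,t)$, all centers $r(s,t)$, and the shared table for a copy $G^\circ$ of $G$.

If $\lambda(s,t)<K$, then $\lambda'(s,t)<K+f\le2q$, and Theorem 4(b) answers the query. It remains to handle pairs within one $K$-class.

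**Distributing space among classes.** Contract the $K$-classes in a Gomory–Hu tree, and root the resulting tree. Its edges have weight less than $K$. For a $K$-class $U$, let $A_U$ consist of the vertices of $G$ in the subtree of $U$, excluding the child subtree with the most vertices of $G$, if $U$ has a child. Then
$$U\subseteq A_U,\qquad c(A_U)<2K,\qquad\sum_U|A_U|\le n\ell.$$
For the last bound, move upward from the class of a vertex $v$. At each proper ancestor $U$ with $v\in A_U$, the subtree size at least doubles.

Let $H_U$ be the disjoint union of $G[A_U]$ and $G^\circ$. For every edge $uv$ of $G$ with $u\in A_U$ and $v\notin A_U$, consider deleting $u^\circ v^\circ$ and inserting $uv^\circ$. These are fewer than $4K$ changes. They turn $H_U$ into a copy of $G$ containing $U$, together with a separate part that has no terminals and so affects no value $\mu_S(T)$.

Consequently, for a spider with terminals in $U$, the structure of Theorem 4 on $H_U$ answers queries about any $2f$-update of $G$. We simply add these changes to each query.

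For each $K$-class $U$ with $|U|\ge2$, sample $\Theta(f\ell^{10})$ spiders and build these structures. They all use the same shared table. The total space is
$$\tilde O\Big(q^2n^2+fq^2\sum_U|A_U|^2\Big)=\tilde O(f^3n^2).$$

**Query.** Let $s,t\in U$ and $r=r(s,t)$. Perform the following steps, and then perform them again with $s$ and $t$ exchanged.

1. If $t=r$, skip this pass.
2. Let $G''$ be $G'$ with $f$ further copies of the edge $sr$. If $s=r$, let $G''=G'$.
3. Consider each spider of $U$ in which $t$ and $r$ are terminals. The prefixes containing exactly one of $t,r$ form at most two intervals. Query these intervals in $G''$.

Return the smallest value found. The time is $\tilde O(f\cdot q^7)=\tilde O(f^8)$.

**Correctness.** Suppose the update makes $f_+$ insertions and $f_-$ deletions. Then $\lambda'(s,t)\le\lambda(s,t)+f_+$.

Every value found is the value in $G''$ of a cut separating $t$ from $r$. If this cut also separates $t$ from $s$, its value is at least $\lambda'(s,t)$. Otherwise it cuts the $f$ added edges, and its value is at least
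$$\lambda(t,r)-f_-+f\ \ge\ \lambda(s,t)+f_+\ \ge\ \lambda'(s,t).$$
So no value found is too small.

Conversely, let $X$ be a minimum $(s,t)$-cut of $G'$, taking the side that does not contain $r$. By symmetry, assume $t\in X$ and $s\notin X$. Then
$$c(X)\le\lambda'(s,t)+f_-\le\lambda(s,t)+f\le\lambda(t,r)+f.$$
By Theorem 3, with probability at least $9/10$ some sampled spider has $t$ and $r$ as terminals and captures $X$ or $\overline X$. The corresponding prefix contains exactly one of $t,r$, so it is queried. The cut $X$ has value $\lambda'(s,t)$ in $G''$. Allowing for algebraic errors, the answer is correct with probability at least $2/3$.

**All queries at once.** There are $n^{O(f)}$ possible queries. Build $O(f\log n)$ independent copies and return the majority answer. By a Chernoff bound and a union bound, all answers are correct with probability at least $1-1/n$. The space becomes $\tilde O(f^4n^2)$ and the query time $\tilde O(f^9)$.

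**Reporting a cut.** Build the structure for $f+1$ updates. A vertex $v\ne t$ lies on the $s$-side of every minimum $(s,t)$-cut of $G'$ exactly when inserting the edge $vt$ increases the value. These vertices form a minimum cut, and $n$ queries find them. ∎

### Proof of Theorem 2

We use the isolating-cut sampling of Li and Panigrahi [LP20]. Fix $\rho\in S_0$. Choose $j\in\{1,\dots,\ell\}$ uniformly, and sample $R\subseteq S_0\setminus\{\rho\}$ at rate $2^{-j}$. Put $S=R+\rho$, and abbreviate $\mu_S(\{v\})$ to $\mu(v)$.

For every $v\in R$, the number $\mu'(v)$ is the value of a cut of $G'$ that splits $S_0$. Let $X$ be an optimal Steiner cut of $G'$ with $\rho\notin X$. With probability $\Omega(1/\ell)$ we have $|X\cap R|=1$, and then $\min_{v\in R}\mu'(v)$ is the optimum. So $O(f\ell^2)$ samples suffice for all updates simultaneously, with high probability. We show how to compute this minimum for one sample.

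Build a balanced binary tree on $R$, with node sets $D_\nu$. For each level, apply Theorem 4 with $H_1=G$, $H_0$ empty and $q=f+1$ to the spider with terminal set $S$ whose legs are the node sets of that level. Use the majority answer of $O(f\log n)$ independent copies, so that all answers are correct with high probability.

We can now evaluate any $\mu'_S(D_\nu)$. We can also test whether $u\in M'(D_\nu)$, because this holds exactly when inserting the edge $u\rho$ increases that value.

By (1), applied in $G'$, a vertex $u$ lies in $M'(\{v\})$ for at most one $v\in R$. Descending the tree finds this $v$, if it exists, with $O(\ell)$ tests. Do this for each of the at most $2f$ endpoints of updated edges. The *candidates* are the vertices $v$ found in this way, together with the $2f+1$ vertices of $R$ with smallest $\mu(v)$, or all of $R$ if it has fewer vertices.

Suppose $v$ is not a candidate. Then $M'(\{v\})$ contains no endpoint of an updated edge, so $\mu'(v)\ge\mu(v)$. The sets $M(\{x\})$ of the $2f+1$ vertices $x$ with smallest $\mu(x)$ are disjoint, so one of them contains no endpoint either. For that $x$,
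$$\mu'(x)\le\mu(x)\le\mu(v)\le\mu'(v).$$
Hence a candidate attains the minimum.

There are $\tilde O(f^2)$ structures in total, each of size $\tilde O(f^2n^2)$. Each receives $\tilde O(f)$ queries of cost $\tilde O(f^6)$. This gives space $\tilde O(f^4n^2)$ and query time $\tilde O(f^9)$. For the best candidate $v$, a further $n$ membership tests report the cut $M'(\{v\})$. ∎
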